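\documentclass[conference,twocolumn]{IEEEtran}
\usepackage{amsfonts,amsmath,amssymb,cite}

\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Xu}{\underline{X}}
\newcommand{\Wu}{\underline{W}}
\newcommand{\Vu}{\underline{V}}
\newcommand{\Cb}{\bar{C}}
\newcommand{\CE}{C_{\rm E}}
\DeclareMathOperator{\maj}{maj}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{On the Capacity Gain from Entanglement in Classical Wireline Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper proves that shared entanglement can increase the capacity of a
network of noiseless, classical, point-to-point links carrying independent
messages, and that the gain can be polynomial in the size of the network. For
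infinitely many $k$, we construct an acyclic network with $k$ unicast sessions
and $O(k)$ unit-capacity links in which entangled nodes deliver every message
at rate $1$ without error, while no classical code has average rate above
$k^{-1/700}$. The converse covers nonlinear codes of any block length with
vanishing error probability. It treats interference as channel noise and then
replaces the resulting noisy channels by bit-pipes in a stacked network. The
gain persists when the links are noisy channels, although entanglement does
not increase the capacity of any one of them.
\end{abstract}

\section{Introduction}
Shannon's formula for the capacity of a discrete memoryless channel
(DMC)~\cite{Shannon} remains valid when the transmitter and the receiver share
quantum entanglement~\cite{BSST}. Other problems behave differently.
Entanglement can increase zero-error capacity~\cite{LMMOR}, and it can reduce
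the communication needed to compute a function~\cite{CleveB,BCvD}. It can also
enlarge the capacity regions of interference and multiple access
channels~\cite{QuekS,LALS}. In these examples a nonlocal game is built into
the channel law or into the function to be computed.

A wireline network has no evident place for such a game. Its links are
bit-pipes, its messages are independent, and each sink asks only for a
message~\cite{ACLY}. Entanglement gives no gain for a single session, since
the min-cut bound still applies. Leung, Oppenheim and Winter~\cite{LOW} showed
that it gives no gain in the butterfly network either. They also observed that
the entanglement-assisted region of a network of bit-pipes is the
entanglement-assisted region for sending qubits over the same graph with
quantum links. To our knowledge, it has remained open whether this region can
exceed the classical network coding region.

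This paper proves that it can, and by a large factor. We first give a network
with twelve unicast sessions in which one four-qubit state per network use
yields sum rate $12$, while classical codes are limited to $12-\frac16$. We
then prove a product theorem for classical capacity. It turns this small gap
into a factor of $k^{1/700}$ for networks with $k$ sessions. The gain never
exceeds $k$, so its worst-case order is $k^{\Theta(1)}$. We have not tried to
optimize the exponent.

The product theorem rests on the method that Jalali and Effros~\cite{JalaliE}
used to separate source-network coding from channel coding, which builds on
the stacked networks of~\cite{KEM}. When a code is run independently in many
layers, the inputs to the copies of a channel are i.i.d. The channel can then
be emulated by a bit-pipe whose rate is the mutual information across it. We
apply this to channels that are created by the code itself, with the messages
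of other users as their noise. It matters here that emulation costs the mutual
information, since we have no useful bound on the capacity of these channels.

Several other ingredients come from earlier work. The quantum step is Mermin's
measurement of a GHZ state~\cite{Mermin}, used to add numbers modulo $4$ as
in~\cite{BCvD}. The twelve-session network sets a Fano constraint against a
non-Fano constraint, as in~\cite{DFZ}, and enforces them with masking
messages, as in~\cite{EEL}. Its converse is an entropic Bell inequality in the
sense of~\cite{BraunsteinC}. Products have been used to amplify the gap
between linear and nonlinear index codes~\cite{BKL}, and the gap between
coding and routing~\cite{BGS}. From the latter we take the device of replacing
edges by sessions. The closest product theorem for general codes is that
of~\cite{ArbabK}, which concerns index coding and hence a single bottleneck
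link. Our example needs several bottlenecks with separate encoders.

Notation and definitions occupy Sections~\ref{sec:not} and~\ref{sec:setup}.
Section~\ref{sec:stack} uses the stacked network to express capacity in terms
of noisy channels. Section~\ref{sec:results} contains the main results, first
for twelve sessions and then for many.

\section{Notation}\label{sec:not}
Logarithms are to base $2$, and $[k]=\{1,\ldots,k\}$. For random variables
$X_1,\ldots,X_k$ and $\Sc\subseteq[k]$, we write $X_{\Sc}=(X_j)_{j\in\Sc}$. An
underlined symbol such as $\Xu$ is a vector with one entry for each layer of a
stacked network.

Addition modulo $2$ is written $\oplus$. The majority of three bits is
$\maj(a_1,a_2,a_3)=a_1a_2\oplus a_1a_3\oplus a_2a_3$. Over the integers,
\begin{equation}\label{eq:carry}
a_1+a_2+a_3=(a_1\oplus a_2\oplus a_3)+2\maj(a_1,a_2,a_3).
\end{equation}
A GHZ state is the four-qubit state $(|0000\rangle+|1111\rangle)/\sqrt2$, and
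$\mathrm{i}=\sqrt{-1}$.

\section{The problem setup}\label{sec:setup}
A network $\Nc$ is a directed acyclic graph, possibly with parallel edges,
together with $k$ sessions. Each edge is a bit-pipe of capacity $1$. Session
$j$ has a source node with no incoming edges and a sink node with no outgoing
edges, and these $2k$ nodes are distinct. Source $j$ holds a message $X_j$,
which sink $j$ must decode. The messages are independent and uniform.

In a \emph{classical code} of block length $n$, the nodes act in topological
order. Each node places $n$ bits on each outgoing edge, as a function of its
message or of the bits it has received. In an \emph{assisted code}, the nodes
also share a quantum state that is independent of the messages. Each node
obtains its outputs from a measurement of its share, chosen according to its
inputs. The edges still carry only classical bits.

A vector $(R_1,\ldots,R_k)$ is achievable if there is a sequence of codes with
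$n\to\infty$, $H(X_j)/n\to R_j$ for all $j$, and error probability tending to
$0$. Let $C(\Nc)$ and $\CE(\Nc)$ be the suprema of the average rate
$\frac1k\sum_jR_j$ for classical and assisted codes, respectively. Shared
classical randomness does not change $C(\Nc)$, since its best value can be
fixed. An assisted code is \emph{perfect} if $n=1$, each message is one bit,
and all sinks decode correctly with certainty for every value of the messages.
A perfect code shows that $\CE(\Nc)\geq1$.

Our converses use the capacity constraints of only some edges. A \emph{marked
network} has a distinguished set of edges, called \emph{bottlenecks}, such
that every directed path contains at most one of them, and every path from a
source to its own sink contains one. Define the following sets.
\begin{itemize}
\item $\Sc_e$ is the set of sources with a path to the tail of bottleneck $e$.
\item $\Hc_j$ is the set of bottlenecks that lie on a path to sink $j$. We say
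that sink $j$ \emph{hears} them.
\item $\Kc_j$ is the set of sources with a path to sink $j$ that avoids all
bottlenecks. We say that sink $j$ \emph{knows} their messages. Note that
$j\notin\Kc_j$.
\end{itemize}
In the \emph{relaxation} of $\Nc$, each bottleneck $e$ carries an arbitrary
function $W_e\in\{0,1\}^n$ of $X_{\Sc_e}$, and sink $j$ decodes from its
\emph{view}
\begin{equation}\label{eq:view}
V_j=(W_{\Hc_j},X_{\Kc_j}).
\end{equation}
Let $\Cb(\Nc)$ be the supremum of the average rates achievable in the
relaxation. It is at most the number of bottlenecks. In any classical code for
$\Nc$, the inputs of sink $j$ are functions of $V_j$. Hence
\begin{equation}\label{eq:relax}
C(\Nc)\leq\Cb(\Nc).
\end{equation}

The \emph{interference graph} of $\Nc$ is the undirected graph on $[k]$
obtained by joining each $j$ to every other element of
$\Kc_j\cup\bigcup_{e\in\Hc_j}\Sc_e$. Thus $V_j$ depends only on $X_j$ and the
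messages of the neighbors of $j$.

\section{Stacked network}\label{sec:stack}
A \emph{noisy code} for a marked network consists of independent random
variables $X_1,\ldots,X_k$ and one point-to-point channel for each bottleneck,
with joint distribution
\[
\prod_{j}p_j(x_j)\prod_{e}p_e(w_e|x_{\Sc_e}).
\]
The alphabets are arbitrary finite sets, and the views are given
by~\eqref{eq:view}. A noisy code need not respect the edge capacities, and its
sinks need not decode anything. The $N$-fold stacked network runs $N$ copies
of it, called layers, and lets the copies of each node cooperate.

We use the following channel simulation theorem~\cite{BSST,CPC,Cuff}. Let
$(X,W)$ have finite alphabets, let $r>I(X;W)$, and let $\Xu$ consist of $N$
i.i.d.\ copies of $X$. Then there are an encoder that maps $\Xu$ to
$\lceil Nr\rceil$ bits and a decoder that maps these bits to $\Wu$, both using
common randomness independent of $\Xu$, such that the total variation distance
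between the law of $(\Xu,\Wu)$ and that of $N$ i.i.d.\ copies of $(X,W)$ tends
to $0$ as $N\to\infty$.

\begin{theorem}\label{thm:stack}
For any marked network with $k$ sessions, $\Cb(\Nc)$ is the least constant
$c\geq0$ such that every noisy code satisfies
\begin{equation}\label{eq:noisy}
\frac1k\sum_{j=1}^kI(X_j;V_j)\leq c\,\max_eI(X_{\Sc_e};W_e).
\end{equation}
\end{theorem}
\begin{IEEEproof}
\begin{itemize}
\item[i.] Any such $c$ is at least $\Cb(\Nc)$. A code of block length $n$ for
the relaxation is a noisy code with $I(X_{\Sc_e};W_e)\leq n$. Along a sequence
of codes achieving $(R_1,\ldots,R_k)$, Fano's inequality gives
$I(X_j;V_j)/n\to R_j$. So~\eqref{eq:noisy} yields $\frac1k\sum_jR_j\leq c$.

\item[ii.] Inequality~\eqref{eq:noisy} holds with $c=\Cb(\Nc)$. Fix a noisy
code, a number $r>\max_eI(X_{\Sc_e};W_e)$, and $\eta\in(0,1)$. In the $N$-fold
stacked network, give session $j$ a random codebook of
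$\lceil2^{N(1-\eta)I(X_j;V_j)}\rceil$ words, with entries drawn i.i.d.\ from
$p_j$. Let $\Xu_j$ be the word selected by its message. Averaged over the
codebooks, $\Xu_1,\ldots,\Xu_k$ are independent, and each is i.i.d.\ across
the layers.

Suppose first that each layer uses the channels $p_e$. Sink $j$ can form
$\Vu_j$, because it can compute the codewords of the messages that it knows.
The pair $(\Xu_j,\Vu_j)$ is i.i.d.\ and independent of the other words in
codebook $j$. Therefore joint typicality decoding has vanishing error
probability.

Now replace the $N$ copies of each channel $p_e$ by a bit-pipe carrying
$\lceil Nr\rceil$ bits, using the simulation theorem with independent common
randomness for each $e$. Given the messages and the codebooks, the outputs
$\Wu_e$ are independent in both systems, and the law of $\Wu_e$ depends only
on $\Xu_{\Sc_e}$. So the joint law of messages, codebooks and outputs changes
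in total variation by at most the sum of the simulation errors. The error
probability still vanishes.

Fixing the best codebooks and common randomness gives codes for the relaxation
with $n=\lceil Nr\rceil$. They achieve the rates $(1-\eta)I(X_j;V_j)/r$, whose
average is therefore at most $\Cb(\Nc)$. Let $\eta\downarrow0$ and
$r\downarrow\max_eI(X_{\Sc_e};W_e)$.
\end{itemize}
\end{IEEEproof}

\section{Increasing capacity with entanglement}\label{sec:results}
\subsection{A network with twelve sessions}
The marked network $\Bc$ has the twelve messages
\[
A_1,A_2,A_3,\quad B_1,B_2,B_3,\quad P,Q,\quad M_0,M_1,M_2,M_3.
\]
Write $A=(A_1,A_2,A_3)$, and similarly for other indexed families. Put
$G_i=(A_i,B_i)$. Throughout this subsection and the appendix,
$\{i,j,l\}=\{1,2,3\}$.

Table~\ref{tab:links} lists the eleven bottlenecks, and Table~\ref{tab:sinks}
lists the sinks. Each bottleneck has its own tail node and head node. An edge
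runs to its tail from the source of each message on which it may depend. An
edge runs to each sink from the head of each bottleneck it hears, and from the
source of each message it knows. Apart from the bottlenecks, this makes
$39+32+61=132$ edges.

\begin{table}[t]
\caption{The bottlenecks of $\Bc$}\label{tab:links}
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lll}
\hline
Name & Depends on & Value in the assisted code\\
\hline
$E_1$ & $A_2,A_3$ & $A_2\oplus A_3$\\
$E_2$ & $A_1,A_3$ & $A_1\oplus A_3$\\
$E_3$ & $A_1,A_2,P$ & $A_1\oplus A_2\oplus P$\\
$S$ & $A,Q$ & $\sigma\oplus Q$\\
$T$ & $A,B,M$ & $\tau\oplus M_0\oplus M_1\oplus M_2\oplus M_3$\\
$U_i$ & $G_j,G_l$ & $B_j\oplus B_l\oplus A_jA_l$\\
$F_i$ & $G_i$ & a measurement outcome\\
\hline
\end{tabular}
\end{table}

\begin{table}[t]
\caption{The sinks of $\Bc$}\label{tab:sinks}
\centering
\renewcommand{\arraystretch}{1.2}
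\begin{tabular}{lll}
\hline
Wants & Hears & Knows\\
\hline
$A_i$ & $S,E_i$ & $P,Q$\\
$B_i$ & $T$ & all messages except $B_i$\\
$P$ & $E_3,E_1,E_2$ & nothing\\
$Q$ & $S,E_1,E_2,U_1,U_2,U_3$ & nothing\\
$M_i$ & $T,U_i,E_i$ & $P,G_i$, and $M$ except $M_i$\\
$M_0$ & $T,S,F_1,F_2,F_3$ & $Q,M_1,M_2,M_3$\\
\hline
\end{tabular}
\end{table}

\begin{theorem}\label{thm:base}
The network $\Bc$ has a perfect assisted code that uses one GHZ state, while
\begin{equation}
C(\Bc)\leq\Cb(\Bc)\leq\frac{71}{72}.
\end{equation}
\end{theorem}
\begin{IEEEproof}
\begin{itemize}
\item[i.] The assisted code. Each message is one bit. Let $g_i=A_i+2B_i$, and
define
\begin{align*}
\sigma&=A_1\oplus A_2\oplus A_3,\\
\tau&=B_1\oplus B_2\oplus B_3\oplus\maj(A).
\end{align*}
By~\eqref{eq:carry},
\begin{equation}\label{eq:mod4}
g_1+g_2+g_3\equiv\sigma+2\tau\pmod 4.
\end{equation}
The bottlenecks carry the values in Table~\ref{tab:links}, and every other
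edge forwards one bit.

Eleven sinks need no entanglement. Sink $A_i$ finds $\sigma$ from $(S,Q)$ and
$A_j\oplus A_l$ from $(E_i,P)$, and adds them. Sink $B_i$ solves for the only
unknown in $T$. Sink $P$ computes $E_1\oplus E_2\oplus E_3$. Sink $Q$ uses
\[
U_1\oplus U_2\oplus U_3=\maj(A)=A_3\oplus E_1E_2
\]
to find $A_3$, then $\sigma=A_3\oplus E_1\oplus E_2$, and then $Q$. Sink $M_i$
computes
\[
\tau=U_i\oplus B_i\oplus A_i(A_j\oplus A_l)
\]
and reads $M_i$ from $T$.

The tails of $F_1,F_2,F_3$ and the sink of $M_0$ share a GHZ state. The tail
of $F_i$ applies ${\rm diag}(1,\mathrm{i}^{g_i})$ to its qubit. The sink finds
$\sigma$ from $(S,Q)$ and applies ${\rm diag}(1,\mathrm{i}^{-\sigma})$. Each
of the four nodes then applies a Hadamard gate and measures in the
computational basis. Operations at different nodes commute, so we may apply
the four phase gates first. By~\eqref{eq:mod4}, they produce
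\[
\big(|0000\rangle+(-1)^{\tau}|1111\rangle\big)/\sqrt2 .
\]
After the Hadamard gates, the amplitude of $f\in\{0,1\}^4$ is proportional to
$1+(-1)^{\tau+f_1+f_2+f_3+f_4}$. So the four outcomes have parity $\tau$.
Three of them reach the sink as $F_1,F_2,F_3$, and the fourth is its own. It
thus learns $\tau$ and reads $M_0$ from $T$.

\item[ii.] The classical converse. We use the following lemma, whose proof is
in Appendix~A.
\begin{lemma}\label{lem:ineq}
Consider a rate vector that is achievable in the relaxation of $\Bc$, and let
$1-\delta(Z)$ be the rate of message $Z$. Then every $\delta(Z)$ is
nonnegative, and
\begin{align}
&\sum_{i=1}^3\big(2\delta(A_i)+2\delta(B_i)+\delta(M_i)\big)\nonumber\\
&\qquad+\delta(P)+\delta(Q)+6\delta(M_0)\geq1.\label{eq:ineq}
\end{align}
\end{lemma}
No coefficient in~\eqref{eq:ineq} exceeds $6$, so $\sum_Z\delta(Z)\geq\frac16$.
The average of the twelve rates is therefore at most $1-\frac1{72}$.
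\end{itemize}
\end{IEEEproof}

\subsection{Networks with many sessions}
To enlarge the gap, we replace each bottleneck of $\Bc$ by a session of
another network. Let $\Nc$ be a marked network with $m$ sessions. Take $m$
copies $\Bc_1,\ldots,\Bc_m$ of $\Bc$. For each of the eleven bottlenecks $e$
of $\Bc$, take a copy $\Nc^{e}$ of $\Nc$ and number its sessions by $[m]$. The
numbering may depend on $e$. For every $j$ and $e$, delete the edge $e$ from
$\Bc_j$, identify its tail with source $j$ of $\Nc^e$, and identify its head
with sink $j$ of $\Nc^e$.

Call the resulting network $\Nc'$. Its $12m$ sessions are those of the
$\Bc_j$, indexed by pairs $(j,s)\in[m]\times[12]$. Its bottlenecks are those
of the $\Nc^e$. A path that leaves some $\Nc^e$ ends at a sink of $\Nc'$ in
the next step. Hence $\Nc'$ is acyclic, and each path contains at most one
bottleneck. A path from source $(j,s)$ to its own sink must cross some $\Nc^e$
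from source $j$ to sink $j$, so it contains a bottleneck. Thus $\Nc'$ is a
marked network.

A classical code for $\Nc'$ need not decode at the sinks of $\Nc^e$. It could
let interference through and cancel it against interference that arrives by
way of another $\Nc^{e'}$. We choose the numberings to rule this out.

\begin{theorem}\label{thm:product}
Suppose that the interference graph of $\Nc$ has maximum degree $\Delta$, and
that $m>20\Delta^2$. Then the numberings can be chosen so that
\begin{equation}
\Cb(\Nc')\leq\Cb(\Bc)\,\Cb(\Nc).
\end{equation}
The maximum degree $\Delta'$ of the interference graph of $\Nc'$ satisfies
$\Delta'+1\leq132(\Delta+1)$.
\end{theorem}
\begin{IEEEproof}
Let $\Gamma_e$ be the interference graph of $\Nc^e$, on the vertex set $[m]$.
By the theorem of Sauer and Spencer~\cite{SauerS}, two graphs on $m$ vertices
with maximum degrees $\Delta_1$ and $\Delta_2$ can be placed on the same $m$
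vertices with no common edge whenever $2\Delta_1\Delta_2<m$. We place the
graphs $\Gamma_e$ one at a time, with $\Delta_1\leq10\Delta$ and
$\Delta_2=\Delta$. This makes all eleven of them edge-disjoint.

Consider any noisy code for $\Nc'$, and let $r$ be the maximum on the right
side of~\eqref{eq:noisy}. Write $X_j=(X_{j,s})_{s\in[12]}$ for the source
variables of $\Bc_j$. Below, $\Sc_e$, $\Hc_s$ and $\Kc_s$ refer to $\Bc$. Put
$Z_{j,e}=X_{j,\Sc_e}$. Let $Y_{j,e}$ be the view of sink $j$ in $\Nc^e$ when
$Z_{1,e},\ldots,Z_{m,e}$ are regarded as the source variables of $\Nc^e$. By
the construction of $\Nc'$, the view of its sink $(j,s)$ is
\begin{equation}\label{eq:compview}
V_{j,s}=\big((Y_{j,e})_{e\in\Hc_s},\,X_{j,\Kc_s}\big).
\end{equation}

\begin{itemize}
\item[i.] Fix $e$. The variables $Z_{1,e},\ldots,Z_{m,e}$ are independent.
Together with the channels on the bottlenecks of $\Nc^e$, they form a noisy
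code for $\Nc^e$. Theorem~\ref{thm:stack} gives
\begin{equation}\label{eq:inner}
\sum_{j=1}^mI(Z_{j,e};Y_{j,e})\leq m\,\Cb(\Nc)\,r.
\end{equation}

\item[ii.] Fix $j$. Represent each channel of the noisy code as a function of
its input and an independent noise variable. Let $\Xi_{j,e}$ consist of the
noise variables in $\Nc^e$ and the $X_{j'}$ for all neighbors $j'$ of $j$ in
$\Gamma_e$. Then $Y_{j,e}$ is a function of $(Z_{j,e},\Xi_{j,e})$. Since the
graphs $\Gamma_e$ are edge-disjoint, the neighborhoods of $j$ in them are
disjoint. So the eleven variables $\Xi_{j,e}$ and $X_j$ are mutually
independent, and
\[
p\big((y_{j,e})_e\,|\,x_j\big)=\prod_ep(y_{j,e}|z_{j,e}).
\]
That is, $X_j$ and the channels $Z_{j,e}\to Y_{j,e}$ form a noisy code for
$\Bc$. By~\eqref{eq:compview}, its views are the $V_{j,s}$.

\item[iii.] Take independent realizations of these $m$ noisy codes and regard
them as a single noisy code for $\Bc$, with vector alphabets. All mutual
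informations add. Theorem~\ref{thm:stack} and~\eqref{eq:inner} give
\begin{align*}
&\frac1{12}\sum_{s=1}^{12}\sum_{j=1}^mI(X_{j,s};V_{j,s})\\
&\qquad\leq\Cb(\Bc)\max_e\sum_{j=1}^mI(Z_{j,e};Y_{j,e})\\
&\qquad\leq m\,\Cb(\Bc)\,\Cb(\Nc)\,r.
\end{align*}
After division by $m$, this is~\eqref{eq:noisy} for $\Nc'$ with
$c=\Cb(\Bc)\Cb(\Nc)$. The noisy code was arbitrary, so
Theorem~\ref{thm:stack} shows that $\Cb(\Nc')\leq c$.
\end{itemize}

Finally, by~\eqref{eq:compview}, the sessions $(j,s)$ and $(j',s')$ can be
adjacent only if $j=j'$, or if $j$ and $j'$ are adjacent in some $\Gamma_e$.
Hence $\Delta'+1\leq12(11\Delta+1)\leq132(\Delta+1)$.
\end{IEEEproof}

The degree grows only by a constant factor, so the construction can be
iterated with only a constant-factor growth in size at each step. This gives
our main result.

\begin{theorem}\label{thm:main}
For every integer $t\geq0$, there is a network $\Nc_t$ with $k=132^{2t}$
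sessions and at most $132k$ edges that has a perfect assisted code using at
most $k$ GHZ states, and for which
\begin{equation}\label{eq:main}
C(\Nc_t)\leq\Big(\frac{71}{72}\Big)^t\leq k^{-1/700}.
\end{equation}
In particular, $\CE(\Nc_t)\geq k^{1/700}\,C(\Nc_t)$. In the other direction,
every network $\Nc$ with $k$ sessions has $\CE(\Nc)\leq k\,C(\Nc)$.
\end{theorem}
\begin{IEEEproof}
\begin{itemize}
\item[i.] The construction. We build marked networks by induction, maintaining
also that $\Cb(\Nc_t)\leq(71/72)^t$ and that the interference graph has
maximum degree $\Delta_t\leq132^t-1$. Let $\Nc_0$ be a single bottleneck from
a source to its sink.

Given $\Nc_t$, let $\Nc$ be the disjoint union of $1452$ copies of it. Then
$\Cb(\Nc)=\Cb(\Nc_t)$, the maximum degree is still $\Delta_t$, and $\Nc$ has
$m=1452\cdot132^{2t}>20\Delta_t^2$ sessions. Let $\Nc_{t+1}$ be the network
$\Nc'$ of Theorem~\ref{thm:product}. It has $12m=132^{2t+2}$ sessions and at
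most $132m+11\cdot132m=132\cdot12m$ edges. The bounds on $\Cb(\Nc_{t+1})$ and
$\Delta_{t+1}$ follow from Theorems~\ref{thm:base} and~\ref{thm:product}.

For the assisted code, run the code of Theorem~\ref{thm:base} in each $\Bc_j$.
The bit intended for the deleted edge $e$ is sent as message $j$ of $\Nc^e$,
using the perfect code of $\Nc^e$ with its own GHZ states. That code is
correct for every input, so the combined code is perfect. It uses at most
$m+11m=12m$ GHZ states.

Now~\eqref{eq:main} follows from~\eqref{eq:relax} and
\[
\frac{\log(72/71)}{2\log132}=0.001432\ldots>\frac1{700}.
\]

\item[ii.] The upper bound. Let $\mu_j$ be the value of a minimum cut between
source $j$ and sink $j$. The min-cut bound for assisted codes is standard;
see~\cite{CvDNT} for the argument, which we recall. Consider the quantum
mutual information between $X_j$ and everything held on the sink side of the
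cut. It is initially $0$. Local operations on either side do not increase it,
and neither do bits sent out of the sink side. Receiving $n$ classical bits
increases it by at most $n$. The Holevo bound and Fano's inequality then give
$R_j\leq\mu_j$, so $\CE(\Nc)\leq\max_j\mu_j$. Routing the best session alone
shows that $C(\Nc)\geq\frac1k\max_j\mu_j$.
\end{itemize}
\end{IEEEproof}

\subsection{Noisy links and pairwise entanglement}
Neither noiseless links nor prior multipartite entanglement is needed. It is
enough that the two ends of a link share EPR pairs, a resource that leaves the
capacity of that link unchanged~\cite{BSST}.

\begin{corollary}
For $k=132^{2t}$, there is a network with $k$ sessions and at most $140k$
edges with the following property. If its edges are replaced by any
independent DMCs of capacity $1$, then classical codes have average rate at
most $k^{-1/700}$. If adjacent nodes share EPR pairs, then all sessions can
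simultaneously achieve any rate below $1$.
\end{corollary}
\begin{IEEEproof}
Add to $\Nc_t$ one node with no message and no incoming edges. For each of the
at most $4k$ qubits in the code of Theorem~\ref{thm:main}, join the new node
by two edges to the holder of that qubit. The new node can then prepare the
GHZ states and teleport them, using one EPR pair and two bits per qubit. Run
this code in $N$ layers, and protect the $N$ bits on each edge by a channel
code of rate just below $1$. By the union bound, the error probability
vanishes as $N\to\infty$.

Without entanglement, replacing independent DMCs by bit-pipes of the same
capacities leaves the capacity region unchanged~\cite{KEM}. In the bit-pipe
network, the new node sends only constants. So~\eqref{eq:main} applies.
\end{IEEEproof}

\renewcommand{\theequation}{A-\arabic{equation}}
\setcounter{equation}{0}

\section*{Appendix A: Proof of Lemma~\ref{lem:ineq}}
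Fix a sequence of codes for the relaxation that achieves the given rates. We
show that, once the masks $\Omega=(P,Q,M)$ are known, the five bottlenecks
$F_1,F_2,F_3,E_1,E_2$ nearly determine the six messages $(A,B)$. Write
\[
h(\,\cdot\,|\,\cdot\,)=\tfrac1nH(\,\cdot\,|\,\cdot\,,\Omega).
\]
Terms that vanish as $n\to\infty$ are omitted.

For the sink of a message $Z$, let $W$ be the first bottleneck in its row of
Table~\ref{tab:sinks}, and let $V$ be the rest of its view. By
Table~\ref{tab:links}, $V$ is a function of the messages other than $Z$. So
Fano's inequality gives $\frac1nI(Z;W|V)=1-\delta(Z)$. Since $H(W)\leq n$,
\[
0\leq\tfrac1nH(W|Z,V)\leq\delta(Z).
\]
This proves that $\delta(Z)\geq0$. Further conditioning can only reduce the
middle term, and hence
\begin{align}
h(S|A_i,E_i)&\leq\delta(A_i),\label{eq:a1}\\
h(E_3|E_1,E_2)&\leq\delta(P),\label{eq:a2}\\
h(S|E,U)&\leq\delta(Q),\label{eq:a3}\\
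h(T|U_i,E_i,G_i)&\leq\delta(M_i),\label{eq:a4}\\
h(T|S,F)&\leq\delta(M_0).\label{eq:a5}
\end{align}

We first bound the uncertainty in $U_i$. Let $j$ follow $i$ in the cyclic
order $1,2,3$. The triple $(E_i,G_i,\Omega)$ is a function of the messages
other than $B_j$. Those messages and $T$ suffice to decode $B_j$. Therefore
$h(T|E_i,G_i)\geq1-\delta(B_j)$. With~\eqref{eq:a4}, this gives
\begin{align}
h(U_i|T,E_i,G_i)&=h(U_i|E_i,G_i)-h(T|E_i,G_i)\nonumber\\
&\quad+h(T|U_i,E_i,G_i)\nonumber\\
&\leq\delta(B_j)+\delta(M_i).\label{eq:a6}
\end{align}
Given $\Omega$, the tuple $(U_i,E_i,F_j,F_l)$ is a function of $(G_j,G_l)$,
while $F_i$ is a function of the independent variable $G_i$. So conditioning
on $(G_i,F_i)$ does not change the law of this tuple.
Using~\eqref{eq:a1}, \eqref{eq:a5} and~\eqref{eq:a6},
\begin{align}
h(U_i|E,F)&\leq h(U_i|E_i,F_j,F_l)\nonumber\\
&=h(U_i|E_i,F,G_i)\nonumber\\
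&\leq h(S|A_i,E_i)+h(T|S,F)\nonumber\\
&\quad+h(U_i|T,E_i,G_i)\nonumber\\
&\leq\delta(A_i)+\delta(M_0)+\delta(B_j)+\delta(M_i).\label{eq:a7}
\end{align}

Next consider $B_i$. The same independence gives the equality below. The first
inequality holds because sink $B_i$ decodes. The second follows
from~\eqref{eq:a5}, since $S$ is a function of $(A,\Omega)$.
\begin{align}
h(B_i|A_i,F_i)&=h(B_i|A,B_j,B_l,F)\nonumber\\
&\leq h(T|A,B_j,B_l,F)\leq\delta(M_0).\label{eq:a8}
\end{align}

The sinks of $A_1,A_2,A_3$ ensure that $h(A|S,E)=0$. By the chain rule,
\begin{align*}
h(A,B)&\leq h(F,E_1,E_2)+h(E_3|E_1,E_2)\\
&\quad+\sum_{i=1}^3h(U_i|E,F)+h(S|E,U)\\
&\quad+h(A|S,E)+\sum_{i=1}^3h(B_i|A_i,F_i).
\end{align*}
The left side equals $6-\sum_i(\delta(A_i)+\delta(B_i))$. The first term on
the right is at most $5$. By~\eqref{eq:a2}, \eqref{eq:a3}, \eqref{eq:a7}
and~\eqref{eq:a8}, the other terms add up to at most
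\[
\delta(P)+\delta(Q)+6\delta(M_0)
+\sum_{i=1}^3\big(\delta(A_i)+\delta(B_i)+\delta(M_i)\big).
\]
Rearranging gives~\eqref{eq:ineq}.

\end{document}
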